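\documentclass[letterpaper,11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[DIV=13]{typearea}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\df}{\operatorname{def}}

\begin{document}
\title{TASEP in periodic inhomogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the TASEP on $\Z$ whose jump rates depend periodically on the location, with any period and any positive values. No exact formulas are known for this system, not even for its stationary measures or its flux. For the step initial configuration we show that, at every density with non-maximal flux, the height function has GUE Tracy--Widom fluctuations on the scale $t^{1/3+o(1)}$. More generally, the system converges to the directed landscape. The proof rests on an integration by parts formula which holds for arbitrary rates.
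\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Overview}
Fluctuations of the homogeneous totally asymmetric simple exclusion process (TASEP) are understood through exact formulas. They are described by the Tracy--Widom law \cite{Joh}, the KPZ fixed point \cite{MQR}, and the directed landscape \cite{DOV,DV}. When the jump rate depends on the location, the hydrodynamic theory survives \cite{Sep}, but the formulas are lost. Even one slow bond is a hard problem \cite{BSS}. Petrov \cite{Pet} found that the PushTASEP, unlike the TASEP, stays integrable in inhomogeneous space, and proved Tracy--Widom fluctuations for it. He singled out microscopic inhomogeneity as the difficult case for the TASEP, since it changes the local equilibria.

This paper proves Tracy--Widom fluctuations for the TASEP with an arbitrary periodic inhomogeneity. The rates are fixed and need not be close to each other. Already for period two the stationary measures and the flux are unknown; see \cite{LCK} for approximations and simulations.

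Earlier fluctuation results for non-integrable particle systems rely on explicit stationary measures. These include the exponent bounds of \cite{BKS} and the perturbative convergence theorems of \cite{QS,DZ}. In December 2026 Armstrong, and Bou-Rabee, Yang and Zhang, posted preliminary preprints reporting directed landscape limits for planar first and last passage percolation under model-specific assumptions on the weights. We know these works only through the account in \cite{Growth}, which mentions a Brownian limit of Busemann increments. Nothing from them is used here, but there may be overlap with Sections \ref{sec:brown} and \ref{sec:ident}, for which we claim no priority.

\subsection{TASEP in periodic space}
Fix $P\ge1$ and positive rates $\xi_n=\xi_{n+P}$, $n\in\Z$. A particle at $n$ jumps to $n+1$ at rate $\xi_n$ if that site is empty. Initially the sites $n\le0$ are occupied. The \emph{height function} $h(t,n)$ is the number of particles to the right of $n$ at time $t$.

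\subsection{Limit shape}
By subadditivity (cf.\ \cite{Sep}) there is a concave \emph{flux} $j$ such that
\begin{equation}\label{eq:lln}
L^{-1}h(tL,\lfloor nL\rfloor)\to\mathfrak h(t,n)=\max_{0\le\rho\le1}\bigl(j(\rho)t-\rho n\bigr)
\end{equation}
almost surely and in $L^1$. The ratio $j(\rho)/(\rho(1-\rho))$ lies between $\min\xi$ and $\max\xi$. Let $J_*=\max j$.

\begin{theorem}\label{thm:flux}
The flux is continuously differentiable and strictly concave on each of the two intervals where $0<j<J_*$.
\end{theorem}

\subsection{Asymptotic fluctuations}
\begin{theorem}\label{thm:TW}
Let $0<j(\rho)<J_*$ and $v=j'(\rho)$. There is a function $\sigma_t$, regularly varying with index $1/3$, such that
\begin{equation*}
\lim_{t\to\infty}\PP\left(\frac{h(t,\lfloor vt\rfloor)-t\,\mathfrak h(1,v)}{\sigma_t}>-y\right)=F_{GUE}(y),\qquad y\in\R.
\end{equation*}
\end{theorem}

Exchanging particles with holes and reflecting the lattice, we may assume $v>0$. Let $r\colon(0,J_*)\to(0,1)$ be the inverse of the increasing branch of $j$. It is convex. For $p=(n,t)$ and $q=(n',t')$ with $t\le t'$, let $d(p,q)$ be the height at $q$ of the TASEP started at time $t$ from the step at $n$. All these processes use the same clocks, attached to sites. Set
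\begin{equation}\label{eq:S}
S_{\rho,J}(p,q)=J(t'-t)-\rho(n'-n)-d(p,q),\qquad S_J=S_{r(J),J}.
\end{equation}
The main result of the paper is the following.

\begin{theorem}\label{thm:DL}
Let $0<J<J_*$. There are functions $\sigma(L)$ and $\ell(L)\asymp\sigma(L)^2$, regularly varying with indices $1/3$ and $2/3$, such that for $p_L(x,s)=(\lfloor sL\rfloor,\ r'(J)sL+x\ell(L))$ we have
\begin{equation*}
\sigma(L)^{-1}S_J\bigl(p_L(x,s),p_L(y,u)\bigr)\to\LL(x,s;y,u),\qquad L\to\infty,
\end{equation*}
in distribution, uniformly on compact subsets of $\{s<u\}$. Here $\LL$ is the directed landscape.
\end{theorem}

Since $\LL(0,0;0,1)$ has law $F_{GUE}$, this contains Theorem \ref{thm:TW}. By continuity of $\LL$, it also gives the parabolic Airy$_2$ process as the limit of the height profile at a fixed time.

\begin{remark}
Two questions remain open. Densities with $j(\rho)=J_*$ are not covered. Also, we do not prove that the slowly varying factor in $\sigma$ converges. The proof gives $\sigma\asymp L\,(r(J+\sigma^{-1})+r(J-\sigma^{-1})-2r(J))$, so $\sigma\asymp L^{1/3}$ whenever $r''(J)$ exists and is positive.
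\end{remark}

\subsection{Outline}
Invariance under time shifts gives an exact formula for derivatives of correlations (Section \ref{sec:ibp}). It involves a bounded \emph{label} attached to the point where two geodesics split. In Section \ref{sec:tails} we combine it with an opposite inequality, obtained by inserting one period along a competition interface, and prove Theorem \ref{thm:flux}. Section \ref{sec:limits} constructs subsequential scaling limits. In Section \ref{sec:label} we show that the conditional mean of the label given the scaling limit is constant. Hence every limit preserves Brownian motion (Section \ref{sec:brown}), and this identifies it (Section \ref{sec:ident}).

Several ingredients have precursors. Gaussian integration by parts was applied to KPZ models in \cite{Pim,GQ}. Competition interfaces come from \cite{FP}. Lemma \ref{lem:conn} is in the spirit of \cite{Ale}, and Lemma \ref{lem:coal} follows an idea of \cite{BHS}. Section \ref{sec:label} is an analogue of Kesten's ratio limit theorem \cite{Kes}. Section \ref{sec:ident} uses a replacement argument, as do \cite{QS,DZ}.

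The letters $C,c$ denote positive constants, locally uniform in $J$. A variable $Y$ has an \emph{exponential tail} if $\PP(Y>z)\le Ce^{-cz}$. It is \emph{tame} if $\PP(|Y|>z)\le Ce^{-z^c}$. We write $O(\eta^\infty)$ for a quantity smaller than every power of $\eta$.

\section{Integration by parts}\label{sec:ibp}

\subsection{Paths}
Put a Poisson process of \emph{rings} of rate $\xi_n$ on each line $\{n\}\times\R$. A \emph{path} moves up along these lines, makes finitely many horizontal unit steps, and contains no ring. Then $d(p,q)$ is the least number of left steps on a path from $p$ to $q$. Indeed, for both quantities a ring at $n$ replaces $d(n)$ by $\min(d(n-1),d(n+1)+1)$. Minimizing paths are \emph{geodesics}.

The model is invariant under shifts by $P\Z\times\R$. Rotation by $\pi$ reflects the rates and preserves $\mathfrak h$, so all our estimates also hold with the roles of the endpoints exchanged. The existence of a path with given properties is a monotone event. We use the Harris inequality for such events, and the BK inequality \cite{BK} for disjoint paths. Both follow by discretizing time.

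Only the order of the rings matters. When we speak of \emph{extreme} (leftmost or rightmost) geodesics, we allow steps at just one time between consecutive relevant rings. Extreme geodesics of the same type which meet twice coincide in between.

A \emph{passage variable} is $T=\max_i(c_i-d(p_i,q_i))$, for finitely many integers $c_i$ and pairs of points. Let $\Pi(T)$ be the intersection of all paths attaining the maximum. This is a finite union of vertical segments, determined by the extreme geodesics. Adding a ring at $z$ lowers $T$ by $\one_{\Pi(T)}(z)$. For two such sets, or intersections of them, define
\begin{equation}\label{eq:kappa}
\kappa(\Pi,\Pi')=\frac12\sum_{(n,t)}\xi_n\bigl[\one_\Pi(n,t-)\one_{\Pi'}(n,t+)-\one_\Pi(n,t+)\one_{\Pi'}(n,t-)\bigr].
\end{equation}

\begin{lemma}\label{lem:kappa}
Only the first and last times of $\Pi\cap\Pi'$ contribute to \eqref{eq:kappa}. In particular, $|\kappa|\le2\max\xi$.
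\end{lemma}
\begin{proof}
The sets are closed, so nonzero terms occur only in $\Pi\cap\Pi'$. All optimal paths of all variables involved pass through any two points $z,z'$ of this set. Between $z$ and $z'$ they can follow any geodesic from $z$ to $z'$. So $\Pi=\Pi'$ there, and the terms vanish.
\end{proof}

\subsection{The formula}
A superscript $a$ means that all endpoints are moved by $(0,a)$. For a function $F$ on $\Z^k$, let $\nabla_iF$ be its change when the $i$-th argument is lowered by one. Put $\nabla_I=\prod_{i\in I}\nabla_i$ and $\Pi_I=\bigcap_{i\in I}\Pi(T_i)$.

\begin{proposition}\label{prop:ibp}
Let $F=F(T_1,\dots,T_k)$ and $G=G(T'_1,\dots,T'_l)$ grow at most exponentially. Then $\E[F^aG]$ is locally Lipschitz in $a$, and for almost every $a$
\begin{equation}\label{eq:ibp}
\frac{d}{da}\E[F^aG]=\sum_{I,I'\ne\varnothing}\E\bigl[(\nabla_IF)^a\,\nabla_{I'}G\;\kappa(\Pi^a_I,\Pi'_{I'})\bigr].
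\end{equation}
\end{proposition}
\begin{proof}
Periodicity plays no role. Passage variables and the ranges of geodesics have Poisson tails, so we may assume that finitely many rates are nonzero. Call the times of the endpoints \emph{markers}. Our variables depend only on the order of rings and markers, which gives the Lipschitz property. Take $a=0$, and assume that $F$ and $G$ have no common marker.

Add a ring at $(n,t)$ and let $t$ run over $\R$. The pair $(F,G)$ describes a closed polygon. Let $\mathcal A_n=\oint G\,dF$ be the sum of $\frac12(G^-+G^+)(F^+-F^-)$ over its jumps. We compute $\sum_n\xi_n\E\mathcal A_n$ in two ways.

The added ring changes $F$ by $\sum_I\nabla_IF\,\one_{\Pi_I}(n,t)$, and similarly for $G$. By the shoelace formula we obtain minus the right side of \eqref{eq:ibp}.

On the other hand, jumps occur when the added ring passes another ring or a marker. By the Mecke formula, jumps of the first kind contribute
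\begin{equation*}
\sum_{n,n'}\xi_n\xi_{n'}\int\E\bigl[\tfrac12(G^-+G^+)(F^+-F^-)\bigr]dt,
\end{equation*}
where $\pm$ are the two orders of two added rings at $(n,t)$ and $(n',t)$. The summand is antisymmetric in $n,n'$, so this vanishes. Markers of $G$ do not change $F$. Finally, moving a marker of $F$ forward by $da$ moves a ring at $n$ from after the marker to before it with probability $\xi_n\,da$. So the markers of $F$ contribute $-\frac d{da}\E[F^aG]$.
\end{proof}

\begin{corollary}\label{cor:U}
Let $T=\sup_i(c_i-d(p_i,q_i))$ be almost surely finite, with countably many real $c_i$. Then
\begin{equation}\label{eq:U}
\PP(|T^a-T|>z)\le Ce^{-c\min(z^2/|a|,\,z)}.
\end{equation}
If all $p_i$ coincide and $w\ge1$, then $w^{-1/2}\sup_{|a|\le w}(T^a-T)$ has an exponential tail.
\end{corollary}
\begin{proof}
For a passage variable take $F=e^{\vartheta T}$ and $G=e^{-\vartheta T}$ with $|\vartheta|\le1$. Lemma \ref{lem:kappa} and Gronwall's inequality give $\E e^{\vartheta(T^a-T)}\le e^{C|a|\vartheta^2}$. Rounding and monotone limits give \eqref{eq:U}. The last claim follows by chaining over integer $a$. Between consecutive integers, $T^a$ increases by at most the number of rings passed by the starting point.
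\end{proof}

\section{Tail exponents and regularity of the flux}\label{sec:tails}

\subsection{A lower bound on the tail exponent}
Let $\mathcal K=\{(\rho,J)\colon0<J<j(\rho)\}$. For $\zeta\in\mathcal K$ put $M_\zeta(p)=\sup_qS_\zeta(p,q)$ and $M_\zeta=M_\zeta(0)$.

\begin{lemma}\label{lem:theta}
The limit $\theta(\zeta)=-\lim_{z\to\infty}z^{-1}\log\PP(M_\zeta>z)$ exists, and $\PP(M_\zeta>z+P)\le e^{-\theta(\zeta)z}$. It is at most $\xi_0/J$, and is bounded away from zero on compact subsets of $\mathcal K$.
\end{lemma}
\begin{proof}
Stop when $S_\zeta(0,\cdot)$ first reaches a given level, step right to $P\Z$, and restart. This shows that $\PP(M_\zeta>z+P)$ is supermultiplicative. A long interval without rings on the line $0$ gives the upper bound on $\theta$.

Let $L_t=\max_nS_\zeta(0,(n,t))$. By \eqref{eq:lln}, $\E L_t/t\to J-j(\rho)<0$. An added ring lowers $L_t$ by at most one, and at each time this can happen at only one site. So the Doob martingale of $L_t$ has jumps at most one and predictable variation at most $Ct$. Freedman's inequality gives $\PP(L_t>z)\le Ce^{-c(z+t)}$. Summing over integer $t$ gives $\theta>0$. Local uniformity follows from convexity of $M_\zeta$ in $\zeta$.
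\end{proof}

\begin{proposition}\label{prop:chord}
If $\zeta\pm e\in\mathcal K$, where $e=(e_1,e_2)$ and $e_2>0$, then $\theta(\zeta)\ge ce_2$.
\end{proposition}
\begin{proof}
Let $p=(0,a)$, $a>0$. If $M_\zeta>z$, then either $|M_\zeta(p)-M_\zeta|>z/3$, or there are paths from $0$ and from $p$ with $S_\zeta>2z/3$. If these paths meet, one of their endpoints $q$ has $S_\zeta(0,q),S_\zeta(p,q)\ge0$. Then $S_{\zeta+e}(0,q)+S_{\zeta-e}(p,q)\ge e_2a$. By \eqref{eq:U} and the BK inequality,
\begin{equation*}
\PP(M_\zeta>z)\le Ce^{-c\min(z^2/a,\,z)}+\PP(M_\zeta>2z/3)^2+\sum_\pm\PP(M_{\zeta\pm e}\ge e_2a/2).
\end{equation*}
The middle term decays faster than the left side. Optimizing the ratio $a/z$ gives
\begin{equation*}
\theta(\zeta)\ge c\min\Bigl(1,\sqrt{e_2\min\nolimits_\pm\theta(\zeta\pm e)}\Bigr).
\end{equation*}
Let $m=\inf_{|u|<1}\theta(\zeta+ue)/((1-|u|)e_2)$, which is positive. Applying the last bound to $\zeta+ue$ and $(1-|u|)e/2$ gives $m\ge c\min(1,\sqrt m)$. Hence $m\ge c$.
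\end{proof}

Fix $J$ and a small $\delta>0$. For now $r'$ is the right derivative. Put
\begin{equation*}
\Delta=\Delta(J,\delta)=r(J+\delta)+r(J-\delta)-2r(J),\qquad\tau(\delta)=1/(\delta\Delta).
\end{equation*}
If $\Delta=0$, we replace it by an arbitrary number in $(0,\delta)$; this case is excluded after Lemma \ref{lem:trials}. From now on we use the \emph{scaled coordinates} and \emph{weights}
\begin{equation*}
x=\delta^2(t-r'(J)n),\qquad s=n/\tau(\delta),\qquad\M_\delta=\delta S_J.
\end{equation*}
Thus the site plays the role of time. A line $s=\mathrm{const}$ is a \emph{section}, and the region between two sections is a \emph{slab}. Rounding sites to $P\Z$ changes weights by $O(\delta)$, and we ignore it. For a displacement $(x,s)$,
\begin{equation*}
\delta S_{J+\lambda\delta}=\M_\delta+\lambda x-\phi(\lambda)s,\qquad\phi(\lambda)=\bigl(r(J+\lambda\delta)-r(J)-\lambda\delta r'(J)\bigr)/\Delta.
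\end{equation*}
The points $(r(J)+u\delta r'(J)+k\Delta,\ J+u\delta)$ with $|u|\le1$ and $2\le k\le4$ lie in $\mathcal K$. By Proposition \ref{prop:chord}, those with $|u|\le1/2$ have $\theta\ge c\delta$. Therefore
\begin{equation}\label{eq:Theta}
\Theta(p)=\sup_q\bigl(\M_\delta(p,q)-3s+|s|+|x|/2\bigr)\quad\text{has an exponential tail},
\end{equation}
where $(x,s)$ is the displacement from $p$ to $q$. By Corollary \ref{cor:U}, so does its supremum over a unit interval of a section.

\subsection{Paths of typical weight}
Fix $0<s\le4$. Let $L_k$ be the supremum of $\M_\delta(x,0;y,s)$ over $x\in[0,1]$ and $y-x\in[k,k+1]$. Then $L_k+|k|/2$ has an exponential tail. Fix $\vartheta>0$ such that $\E e^{2\vartheta L_k}\le Ce^{-\vartheta|k|}$.

\begin{lemma}\label{lem:conn}
For every $\lambda$ with $0<J+\lambda\delta<J_*$,
\begin{equation}\label{eq:alex}
\sum_k\E\exp\bigl\{\vartheta(L_k+\lambda k+|\lambda|-s\phi(\lambda))\bigr\}\ge c.
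\end{equation}
Moreover, with probability at least $c$ there is $|y|\le C$ such that $\M_\delta(0,0;y,s)\ge-C$.
\end{lemma}
\begin{proof}
By \eqref{eq:lln}, with probability tending to one as $m\to\infty$, some path from $0$ to the section $ms$ has $\delta S_{J+\lambda\delta}\ge-m$. Cut it at its first visits to the sections $is$. Record the integer parts of the starting point, the displacement, and the weight of each piece. Given the displacements, there are at most $2^m$ records of starting points. The BK inequality and an exponential Markov bound give $1/2\le(C\Sigma)^m$, where $\Sigma$ is the sum in \eqref{eq:alex}.

For $\lambda=0$, \eqref{eq:alex} and the second moment bound give $|k|\le C$ with $\PP(L_k\ge-C)\ge c$. Corollary \ref{cor:U} lets us fix the starting point.
\end{proof}

\begin{lemma}\label{lem:box}
The supremum of $\Theta$ over any unit square in scaled coordinates has an exponential tail.
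\end{lemma}
\begin{proof}
Take the square $[0,1]^2$. Reveal the rings backward in $t$, and stop at the first point $p$ of the square with $\Theta(p)\ge z$. The earlier rings are independent of what has been revealed. By the reversed Lemma \ref{lem:conn}, with conditional probability at least $c$ some $(y,0)$ with $|y|\le C$ is joined to $p$ with weight at least $-C$. Then $\Theta(y,0)\ge z-C$.
\end{proof}

\begin{lemma}\label{lem:trials}
There is a constant $A_0$ with the following property. Suppose that with probability $\pi$ there is $q=(n,t)$ with $|n|,t\le T$ and $\delta S_J(0,q)\ge A_0$. Then $\tau(\delta)\le C(T+\delta^{-2})/\pi$.
\end{lemma}
\begin{proof}
Take $m$ sections in $0\le s\le1$, spaced $C(T+\delta^{-2})$ sites apart. On each of them look for the earliest point with $|x|\le C$ and $\M_\delta(0,\cdot)\ge-C$. By Lemma \ref{lem:conn}, with probability at least $c$ we find at least $cm$ points. At each point found we test the shifted event of the hypothesis. The test ends before the search on the next section begins, and succeeds with conditional probability $\pi$. If $m\pi$ is large, then $\PP(\Theta(0)\ge A_0-C)\ge c/2$. For large $A_0$ this contradicts \eqref{eq:Theta}.
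\end{proof}

An interval without rings satisfies the hypothesis, with $T$ and $\pi>0$ independent of the value substituted for $\Delta$. So that value cannot be arbitrarily small. Hence $\Delta(J,\delta)>0$, and $r$ is strictly convex.

\subsection{An upper bound on the tail exponent}
The next argument uses the periodicity in an essential way.

\begin{proposition}\label{prop:surgery}
For $\zeta=(\rho,J)$ with $\rho=r(J)+3\Delta$ we have $\theta(\zeta)\le C\delta$.
\end{proposition}
\begin{proof}
We use the usual last passage representation of the TASEP, with independent exponential weights $\omega_{i,l}$ of rate $\xi_{i-l}$. The \emph{score} of an up-right lattice path is $J\sum\omega$, minus $\rho$ for each horizontal step and $1-\rho$ for each vertical step. Let $m_k$ be the best score of a finite path from $(kP,0)$. Then $m_k$ has the law of $M_\zeta$. Put $\theta=\theta(\zeta)$, $\vartheta=\theta/3$, and $F_k=\operatorname{Cov}(e^{\vartheta m_0},e^{\vartheta m_k})$. We claim that
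\begin{equation}\label{eq:decay}
F_{k+1}\le(1-c\theta^2)F_k,\qquad k\ge1.
\end{equation}

Fix $u,u'\in\R$. For a vertex $z$, let $V(z)+u$ and $V'(z)+u'$ be the best scores of paths to $z$ from $(0,0)$ and from $(kP,0)$, not counting $\omega_z$. Color $z$ red if $V'(z)>V(z)$, and blue otherwise. By path crossing, $V'-V$ increases to the right and decreases upward. So the red vertices of row $l$ are those with $i\ge b_l$, for some $b_l\le\infty$.

In each row, move the red weights $P$ places to the right and fill the gap with fresh weights. The event $\{b_l\le i\}$ depends only on lower rows and on weights to the left of $i$. By periodicity, the new environment has the original law. A best path from $(0,0)$ to a blue vertex is blue, and a best path from $(kP,0)$ to a red vertex is red. Hence the new scores satisfy
\begin{equation*}
\max(\tilde m_0-u,\tilde m_{k+1}-u')\ge\max(m_0-u,m_k-u').
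\end{equation*}

Let $\mathcal E$ be the event that the optimal paths for $m_0$ and $m_k$ meet. Suppose that $\mathcal E$ holds, $m_0-u\in(-2,-1]$, and $m_k-u'\in(-1,0]$. Then the optimal path for $m_0$ turns red by a horizontal step and stays red. In the new environment it can cross the gap and continue along its shifted red part. With conditional probability at least $c$ this gains more than $2$, so that $\tilde m_0>u$. Thus
\begin{multline*}
\PP(m_0>u,\,m_k>u')-\PP(m_0>u,\,m_{k+1}>u')\\
\ge c\,\PP\bigl(\mathcal E,\ m_0-u\in(-2,-1],\ m_k-u'\in(-1,0]\bigr).
\end{multline*}
Integrating against $\vartheta^2e^{\vartheta(u+u')}du\,du'$ gives $F_k-F_{k+1}\ge c\vartheta^2\E[e^{\vartheta(m_0+m_k)};\mathcal E]$. By the BK inequality the last expectation is at least $F_k$. This proves \eqref{eq:decay}.

Now we bound $F_k$ from below. Write $J_\pm=J\pm\delta$, $r_\pm=r(J_\pm)$, $r'_\pm=r'(J_\pm)$, and $D=r'_+-r'_-\ge\Delta/\delta$. Let $z_\pm$ be the vectors with $i-l=1$ and $l=l_\pm:=J_\pm r'_\pm-r_\pm$. By \eqref{eq:lln}, the asymptotic score per unit of $z_\pm$ is $r_\pm\mp\delta r'_\pm-\rho\ge-4\delta D$. Since $l_+-l_-\ge cD$, we can write $(P,0)=a_-z_--a_+z_+$ with $0<a_\pm\le C/D$.

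So for large $k$, with probability at least $1/2$, both sources reach a fixed vertex near $ka_-z_-$ with scores at least $-C_0\delta k$. The best continuation from that vertex is an independent copy of $m_0$. For $u,u'\in[2C_0\delta k,2C_0\delta k+1]$ this gives
\begin{equation*}
\operatorname{Cov}(\one_{m_0>u},\one_{m_k>u'})\ge e^{-3C_0\theta\delta k+o(k)}-e^{-4C_0\theta\delta k+o(k)}.
\end{equation*}
For all other $u,u'$ this covariance is nonnegative, by the Harris inequality. Hence $F_k\ge e^{-3C_0\theta\delta k+o(k)}$. Comparing with \eqref{eq:decay} gives $\theta\le C\delta$.
\end{proof}

\begin{proposition}\label{prop:high}
For every $A$ and all small $\delta$, with probability at least $c_A$ there is $(x,s)$ with $|x|\le C_A$, $0\le s\le C_A$, and $\M_\delta(0,0;x,s)\ge A$.
\end{proposition}
\begin{proof}
Let $\zeta$ be as in Proposition \ref{prop:surgery}, so that $\delta S_\zeta=\M_\delta-3s$. Along a path this quantity has no upward jumps. So a path with $\delta S_\zeta>mA$ contains $m$ consecutive pieces with $\delta S_\zeta>A$. For unit squares $b,b'$ of a grid, let $Q(b,b')$ be the probability that such a piece joins $b$ to $b'$. The BK inequality gives
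\begin{equation*}
\PP(\delta M_\zeta>mA)\le\Bigl(\sup_b\sum_{b'}Q(b,b')\Bigr)^m.
\end{equation*}
By Proposition \ref{prop:surgery} the supremum is at least $e^{-CA}$. By Lemma \ref{lem:box}, $Q(b,b')$ decays exponentially in the distance. Hence $Q(b,b')\ge c_A$ for some pair.

As in Lemma \ref{lem:box}, we move the starting point to a bounded interval of a section, losing $C$ in weight. Some subinterval of length $w$ then works with probability at least $c_Aw$. By Corollary \ref{cor:U}, moving to its endpoint loses more than $1$ with probability at most $Ce^{-c/\sqrt w}$. Taking $w$ small, we get $\PP(\delta M_\zeta>A-C)\ge c_A$. By \eqref{eq:Theta} we may restrict the endpoint to a bounded region. Endpoints with $s<0$ are negligible as $\delta\to0$, since there $S_\zeta\le M_{r(J)+c,J}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flux}}
Proposition \ref{prop:high} at the scale $2\delta$ verifies the hypothesis of Lemma \ref{lem:trials} with $\pi\ge c$ and $T\le C\tau(2\delta)$. Here we use $\tau(2\delta)\ge c\delta^{-2}$. Hence $\Delta(J,2\delta)\le C\Delta(J,\delta)$, locally uniformly in $J$. Since $\Delta(J,\delta)=\int(\delta-|J'-J|)^+r''(dJ')$, the measure $r''$ is locally doubling.

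A doubling measure gives comparable masses to adjacent intervals of equal length. So the middle third of an interval carries at most a fraction $1-c$ of its mass. In particular $r''$ has no atoms, which proves the theorem. We also obtain $\alpha,\alpha'>0$ such that for $1\le\lambda\le c/\delta$
\begin{equation}\label{eq:doubling}
c\lambda^{1+\alpha}\le\phi(\pm\lambda)\le C\lambda^{\alpha'},\qquad c\lambda^{2+\alpha}\le\tau(\delta)/\tau(\lambda\delta)\le C\lambda^{1+\alpha'}.
\end{equation}

\section{Subsequential limits}\label{sec:limits}

\subsection{Tightness}
Fix $J$ and $0<\beta<1/\alpha'$. Let $\mathfrak C$ be the set of subsequential limits in law of $\M_\delta$ as $\delta\to0$. We pass to subsequences along which $\tau(\delta/\eta)/\tau(\delta)$ converges to a continuous function $\tau_\eta$. If $\M\in\mathfrak C$, then for each $\eta>0$ the field $\eta^{-1}\M(\eta^2x,\tau_\eta s;\eta^2y,\tau_\eta u)$ also lies in $\mathfrak C$. We call it $\M$ \emph{at scale $\eta$}.

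\begin{proposition}\label{prop:est}
The fields $\M_\delta$ are tight for locally uniform convergence on $\{s<u\}$, with continuous limits. The following hold uniformly over $\M\in\mathfrak C$.
\begin{enumerate}[\rm(a)]
\item The supremum of $\M(x,s;y,u)+2|x-y|^{1+\beta}$ over $x\in[0,1]$, $y\in\R$, and $0\le s<u\le4$ has an exponential tail.
\item Let $R\ge2$, and restrict $\M$ to $|x|,|y|\le R$ and $s,u\in[0,4]$ with $u-s\ge1/4$. Its supremum norm and a H\"older norm are $R^C$ times tame variables. At fixed points, its increment when $x$ or $y$ changes by $a\le1$ is $\sqrt a+R^Ca$ times a tame variable.
\item The supremum of $|\M(x,s;x,u)|$ over $x\in[0,1]$ and $0\le s<u\le4$ is tame.
\item $\PP(\M(0,0;0,1)>A)\ge c_A$ for every $A$, and $\PP(\max_y\M(0,0;y,1)<-c)\ge c$.
\end{enumerate}
\end{proposition}
\begin{proof}
We work with $\M_\delta$ in regions of size $\delta^{-c}$.

\emph{Upper bound.} Apply Lemma \ref{lem:box} with $\lambda\delta$ in place of $\delta$, for dyadic $1\le\lambda\le c/\delta$. A union bound gives $\M_\delta\le Y+C\lambda^{\alpha'}-\lambda|x-y|/2$ for all these $\lambda$, where $Y$ has an exponential tail. Taking $\lambda\asymp1+|x-y|^{1/\alpha'}$ gives (a).

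\emph{Backtracking.} Apply Lemma \ref{lem:theta} at a fixed point of $\mathcal K$ both of whose coordinates exceed those of $(r(J),J)$. With probability $1-O(\delta^\infty)$, whenever the site of $q$ is not to the right of that of $p$, we have $S_J(p,q)\le\log^2\delta-c|q-p|$ in unscaled units. So a path of weight at least $-\delta^{-1/4}$ contains no such pair with $|q-p|\ge\delta^{-3/2}$. Such paths leave their slab by $o(1)$ only. Two of them cross if their endpoints on two sections are in opposite orders, with gaps at least $C\delta^{1/2}$.

\emph{Lower bound.} Let $|y|\le1$ and $1/4\le s\le4$. Take a large constant $\lambda$ in \eqref{eq:alex}. The terms with $k\le3$ are small by \eqref{eq:doubling}, and those with large $k$ are small by the upper bound. So with probability at least $c$, a path of weight at least $-C$ joins $(0,0)$ to $[3,C]\times\{s\}$. Similarly one joins $[2,C]\times\{0\}$ to $(y,s)$. By the Harris inequality both exist with probability at least $c$. They cross. Exchanging their ends and using (a), we get a path from $(0,0)$ to $(y,s)$ of weight at least $-C$ inside a strip $|x|\le C$, with probability at least $c$.

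Among $z$ disjoint translates of this strip, one contains such a path except with probability $e^{-cz}$. By \eqref{eq:U}, translating back costs more than $z$ with probability at most $Ce^{-cz}$. So $-\M_\delta(0,0;y,s)$ has an exponential tail. For $|y|\le R$, concatenate $R^C$ pieces of scale $cR^{-1/\alpha}$.

\emph{Increments.} Fix two sections, and write $F(x,y)$ for the weight between them. For $a\ge C\delta^{1/2}$, crossing and \eqref{eq:U} give, outside an event of probability $O(\delta^\infty)$,
\begin{equation*}
F(x,y+a)-F(x,y)\le F(x+a,y+a)-F(x+a,y)=F(x,y)-F(x,y-a)+\sqrt a\,Y,
\end{equation*}
with $Y$ tame. So $F(x,\cdot)$ is concave at scale $a$ up to $\sqrt a\,Y$. Iterating over the scales $a,2a,4a,\dots$ up to $1$, to the left for an upper bound and to the right for a lower bound, gives the increment estimate in (b). Smaller increments are differences of two of size about $\delta^{1/2}$.

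Increments in $s$ and $u$ are bounded by decomposing at an intermediate section and using the previous estimates at the smaller scale. On unscaled unit squares, $\M_\delta$ oscillates by $\delta$ times a variable with Poisson tails. Kolmogorov's criterion now gives tightness and (b). Applying (b) at all dyadic scales gives (c).

For (d), concatenate $O(A/\eta)$ paths from Proposition \ref{prop:high} at a small scale $\eta$. They advance by $O(A\tau_\eta/\eta)<1/2$ in $s$, and a typical path finishes the journey. Next, let $Y=\max_y\M(0,0;y,1)$. A sum of $m$ independent copies of $Y$ is dominated by $\max_y\M(0,0;y,m)$, which is $o(m)$ by (a) at a large scale. So $\E Y\le0$. Since $\E Y^+\ge c$ and $Y$ is tame, the last claim follows.
\end{proof}

Each $\M\in\mathfrak C$ is invariant under shifts of $x$ and $s$. It satisfies the composition law $\M(p,q)=\max_x(\M(p;x,s)+\M(x,s;q))$ and the crossing inequality used above. By the backtracking bound it is independent over disjoint slabs. We need two further properties.

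\emph{Locality.} Take boundedly many intervals $I$ of length at most $w^C$, at mutual distance at least $w$. The collections $\max(\M(x,0;y,1),-w)$, $x,y\in I$, are independent up to a total variation error $O(w^{-\infty})$. Indeed, by (a), with this probability they are determined before the limit by the rings in disjoint strips.

\emph{Integration by parts.} Let $F,G$ be smooth functions, with bounded derivatives, of boundedly many variables of the form $\sup_{z,z'}(\M(z,z')+\psi(z,z'))$, where $\psi$ is deterministic. A superscript $a$ now denotes the shift of $x$. In the limit of \eqref{eq:ibp} only first differences survive, so
\begin{equation}\label{eq:stein}
|\E[(F^a-F)G]|\le C|a|\,\|\nabla F\|_\infty\,\E|\nabla G|.
\end{equation}

\subsection{Coalescence}
\begin{lemma}\label{lem:coal}
Fix $y$ and a slab $I\subset(0,1)$. Consider the leftmost geodesics from $(-\varepsilon,0)$ to $(y-\varepsilon,1)$ and from $(\varepsilon,0)$ to $(y+\varepsilon,1)$. The probability that they do not meet in $I$ tends to zero as $\delta\to0$ and then $\varepsilon\to0$. The same holds for rightmost geodesics.
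\end{lemma}
\begin{proof}
Consider the ordered geodesics obtained by shifting the endpoints by $2\varepsilon i$, $0\le i\le1/\varepsilon$. If $N$ consecutive pairs do not meet in $I$, there are $N$ disjoint crossings of $I$. By stationarity it suffices to show that $N$ is tight, uniformly in $\varepsilon$. With high probability all these crossings stay in $|x|\le K$ and have weight at least $-K$, for a large $K$.

Cut $I$ into $m$ slabs of scale $\eta$, and cut their bottom sections into windows of length $c\eta^2$. By (d) and Corollary \ref{cor:U}, with probability at least $c$ every crossing of one small slab from a given window has weight below $-c\eta$. By \eqref{eq:doubling} we can choose $m$ with $cm\eta>K$. By the Harris inequality, a crossing of weight at least $-K$ through a given sequence of windows exists with probability at most $1-c^m$. There are finitely many sequences, so the BK inequality finishes the proof.
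\end{proof}

At a large scale, the lemma also shows that long geodesics with endpoints at bounded distance meet with high probability.

\subsection{Conditioning on distant paths}
Put $e_W(x,x')=W+|x|+|x'|-|x-x'|^{1+\beta}$. For a slab, let $U_W$ be the event that $\M(z,z')\le e_W(x,x')$ for all its points $z=(x,s)$ and $z'=(x',s')$. By (a), $\PP(U_W^c)\le Ce^{-cW}$. Let $X$ be a countable collection of \emph{truncated values} $\max(\M(z,z'),-W)$ with $|x|,|x'|\le W$. In a limit $\M$, the best weight of a path from $z$ to $z'$ through $o$ means $\M(z,o)+\M(o,z')$.

\begin{lemma}\label{lem:screen}
Let $U$ and $E$ be events of positive probability, defined by deterministic upper bounds on values of $\M$ in a slab. Suppose that on $U$:
\begin{enumerate}[\rm(i)]
\item paths which join the endpoints of a value in $X$ and touch $|x|=2W$ have weight at most $-W-1$;
\item paths which touch the strip $|x|\le2W$ satisfy the bounds defining $E$ with margin $1$.
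\end{enumerate}
Then there is a probability measure $\nu^+$, not depending on $E$, such that
\begin{equation}\label{eq:screen}
\PP(X\in\cdot\,,U)\le\PP(X\in\cdot\,,U\mid E)\le\nu^+(\cdot)/\PP(U).
\end{equation}
We may append to $X$ joint limits of bounded variables which, on $U$, are determined by the rings in the strip.
\end{lemma}
\begin{proof}
Before the limit, let $X'$ be $X$ computed from paths inside the strip. Let $E'\supset E$ impose the bounds of $E$ only on paths avoiding the strip. Then $X'$ and $E'$ are independent, and on $U$ they agree with $X$ and $E$. The Harris inequality for the rings outside the strip gives
\begin{equation*}
\PP(X\in\cdot\,,U)\,\PP(E')\le\PP(X\in\cdot\,,U\cap E)\le\PP(X'\in\cdot)\,\PP(E').
\end{equation*}
In particular $\PP(E)\le\PP(E')\le\PP(E)/\PP(U)$.

To pass to the limit, first impose only finitely many of the bounds, slightly relaxed so that $U$ and $E$ are continuity sets. Then (i) and (ii), with a smaller margin, fail on $U$ with arbitrarily small probability. Let $\delta\to0$, and then restore the bounds. The measure $\nu^+$ is a subsequential limit of the laws of $X'$ on a product of compactified lines.
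\end{proof}

\subsection{Spikes}
\begin{lemma}\label{lem:spike}
Fix large $K$ and $W$, and one or two disjoint closed windows $V$ of length $2\varepsilon$. For every small $s_1$ there is $c>0$ with the following property. For each $\M\in\mathfrak C$ and each continuous $\psi$ with $|\psi|\le K/2$, with probability at least $c$:
\begin{enumerate}[\rm(i)]
\item $\bigl|\max_{x,y\in V}(\psi(x)+\M(x,0;y,s_1))-K\bigr|\le1$ for each window;
\item $\M\le e_W$ in the slab $[0,s_1]$, except when both endpoints lie over the same window.
\end{enumerate}
The same holds with $\psi(y)$ in place of $\psi(x)$.
\end{lemma}
\begin{proof}
We work before the limit, in an arbitrarily large bounded region. Cut the slab into $m$ slabs of scale $\eta$, with $3K\le m\eta\le CK$. As $s_1\to0$ we have $\eta\to0$. Over the center of each window put a box of width $C\eta^2$ in each small slab. By (a) and (d), with probability at least $c$ the box contains a path of weight at least $\eta$ from the center of its bottom to the center of its top. We will replace the rings in some boxes by independent copies conditioned on this event.

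Each small slab has boundedly many versions under such replacements, each with a bounded density. So with high probability, in all versions, vertical weights in one small slab are $o(1)$, and all its weights are at most
\begin{equation*}
\eta\log^2(1/\eta+|x|)-\eta(|x-y|/\eta^2)^{1+\beta}.
\end{equation*}
Summing, a path which touches a box and leaves its window has weight below $-1-|x-y|^{1+\beta}$. Paths which avoid the boxes see the original rings. They obey the bound $e_W$, and near the windows their weights are at most $o(1)$. This gives (ii).

Replace all boxes over $V$, and follow $\max_{x\in V,\,y}(\psi(x)+\M_\delta(x,0;y,i\tau_\eta))$ as $i$ grows. It increases by at most $o(1)$ per step and is at least $i\eta-K/2$. Let $i$ be the first index where it reaches $K$, and keep only the first $i+1$ replacements. The rest of the slab changes the maximum by $o(1)$, which gives (i). Thus one of at most $m^2$ deterministic choices of replacements works with probability at least $1/(2m^2)$. Its law has density at most $C^m$.
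\end{proof}

\section{The label of the splitting point}\label{sec:label}

Consider a \emph{triple}: a point $p$, and points $q<q'$ on a later section. Its \emph{label} is $\kappa(\Pi,\Pi')$, where $\Pi$ and $\Pi'$ belong to $-d(p,q)$ and $-d(p,q')$. It comes from the last common point of these sets. Pass to a subsequence along which $\M_\delta$ and all labels used below converge jointly. Write $\kappa$ for the limiting label, and $k=\E[\kappa\mid\M]$. Put
\begin{equation*}
f(z)=\M(p,z),\quad g(z)=\M(z,q),\quad g'(z)=\M(z,q'),\quad T=\M(p,q),\quad T'=\M(p,q').
\end{equation*}
The \emph{level} of $z$ is $g'(z)-g(z)$. It is nondecreasing along each section. The \emph{deficit} of $z$ is
\begin{equation*}
\df(z)=T+T'-2f(z)-g(z)-g'(z)\ge0.
\end{equation*}
Its minimum over the section $s$ is nondecreasing in $s$, and is positive near the section of $q$. Let $s_*$ be the last $s$ at which this minimum vanishes. We say that the triple \emph{splits} if $s_*$ is later than the section of $p$.

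\begin{proposition}\label{prop:const}
There is a constant $k_*$, the same for all triples, such that $k=k_*$ almost surely on the event that the triple splits.
\end{proposition}

We will show that any event of $\M$ contains a fixed proportion of configurations in which the split occurs inside a small standard structure, called a gate. In a gate the mean label does not depend on the event. For notational convenience, $p$ lies on the section $0$, and $q,q'$ lie on the section $1$.

\subsection{Regular contacts}
For $z=(x,s)$, let $H(z,\eta)$ be the least $H\ge1$ with two properties. On the box $|x'-x|\le\eta^2$, $|s'-s|\le\tau_\eta$, the functions $f,g,g'$ differ from their values at $z$ by at most $H\eta$. On each section meeting this box, the level of $z$ is attained within distance $H\eta^2$ of $x$.

The \emph{data} of a slab are $f$ on its bottom and $g,g'$ on its top. They are independent of the slab. Fix $C_1>2/\beta$. The data are \emph{$S$-regular} if each of the three functions $\psi$ satisfies $\psi(x)-\psi(0)\le S(1+|x|)$ for all $x$, and $\psi(x)-\psi(0)\ge-S(1+|x|)$ for $|x|\le S^{C_1}$.

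\begin{lemma}\label{lem:local}
There are integers $C_2,C_3$ with the following property. Let $S$ be large and $W=S^{C_2}$. In the slab $[0,3]$ there is an event $\mathcal R$, the intersection of $U_W$ with an event of the truncated values, such that $\PP(\mathcal R)\ge1-e^{-S^c}$. On $\mathcal R$, for all $S$-regular data:
\begin{enumerate}[\rm(i)]
\item $H(z,S^{-C_3})\le S^{1/4}$ for $z\in[-1,1]\times[1,2]$;
\item each level attained on $[-S,S]\times\{3\}$ is attained at a point $z$ of the section $1$ with $2f(z)+g(z)+g'(z)\ge2f(0)+g(0)+g'(0)-W$;
\item $f(x)+\M(x,0;y,3)+g(y)\le f(0)+g(0)+W^2$ for $|x|\le5W$, and likewise for $g'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be small and $\eta=S^{-C_3}$. We require the bounds (a)--(c) of Proposition \ref{prop:est} for the truncated values, with all tame variables at most $S^\gamma$. We require them at scale $1$, with $R=2S^{C_1}$, and at scale $\eta$. By a union bound on a polynomially fine grid and the H\"older bound, we can include the increment estimate at all points and for all $a\ge\eta^2$. For large $C_2$ the truncation does not affect these lower bounds.

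Compare with the vertical path. For $|x|\le S^{C_1}$, the maximizers which express $f,g,g'$ at $(x,s)$ through the data lie within $S^{C_1}/2$ of $x$. So the level at $(S^{C_1},1)$ is at least the level at $(S^{C_1}/2,3)$, and symmetrically on the left. This gives (ii). Part (iii) follows from $U_W$.

For $1/2\le s\le5/2$, the functions $f,g,g'$ inherit the increment bound $S^\gamma(\sqrt a+S^Ca)$. If $C_3$ is large, then at scale $\eta$ around $z$ they are $S^{2\gamma}$-regular on each section. Repeating the comparison with the vertical path at that scale bounds the displacements of maximizers, and the oscillations in $s$, by $S^{C\gamma}$. This gives (i).
\end{proof}

Fix $s_0>0$, a finite vector $\mathbf m$ of values of $\M$, and a closed set $\mathsf A$, such that
\begin{equation*}
\pi_0=\PP(\mathbf m\in\mathsf A,\ s_0<s_*<1-s_0)>0.
\end{equation*}
By Proposition \ref{prop:est} there is $c_0\in(0,1)$ with the following property. For a slab of scale $\eta$, with probability $1-O(\eta^\infty)$, the vector $\mathbf m$ is within $\eta^{2c_0}$ of a function of $\M$ outside the slab. Let $F_\eta=\{\operatorname{dist}(\mathbf m,\mathsf A)\le\eta^{c_0}\}$.

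For dyadic $\eta$, cut the $s$-axis into slabs $I$ of length $\tau_\eta$. A pair $(I,m)$ is a \emph{contact} if $I$ contains a point $z$ of level $m$ with $\df(z)\le\eta$, whose section is within $\eta^{c_0}$ of $[s_0,1-s_0]$. Put $\epsilon_0=1/(4C_3)$, and fix a small $\eta_0$ depending on $s_0$. The contact is \emph{regular} if $z$ can be chosen with $H(z,\lambda\eta)\le A\lambda^{\epsilon_0}$ for all dyadic $1\le\lambda\le\eta_0/\eta$. Define
\begin{equation*}
N(\eta)=\E\Bigl[\one_{F_\eta}\sum_I\int\one\{(I,m)\text{ is a contact}\}\,dm\Bigr],
\end{equation*}
and let $N_{\rm reg}(\eta)$ count regular contacts only.

\begin{lemma}\label{lem:contacts}
There is $A$, independent of the triple and of $s_0,\mathbf m,\mathsf A$, such that $N_{\rm reg}(2^{-i})\ge2^{-i}\pi_0/4$ for a set of $i$ of lower density at least $2/3$.
\end{lemma}
\begin{proof}
Follow a geodesic of $\M$ to $q$ from a point of zero deficit on the section $s_*$. Along it the level equals $T'-T-\df$. While the deficit grows from $0$ to $\eta$, the level sweeps an interval of length $\eta$. So $N(\eta)\ge\eta\pi_0/2$ for small $\eta$.

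Also $N(\eta)<\infty$ and $N(2\eta)\ge cN(\eta)$. Hence the numbers $C+\log_2(N(2^{1-i})/N(2^{-i}))$ are nonnegative, with asymptotic average at most $C+1$. By the maximal inequality, for a set of $i$ of lower density at least $2/3$, the scale $\eta=2^{-i}$ satisfies
\begin{equation}\label{eq:record}
N(\lambda\eta)\le\lambda^{C_4}N(\eta)\qquad\text{for dyadic }1\le\lambda\le\eta_0/\eta,
\end{equation}
where $C_4=3(C+1)$. We show that at these scales most contacts are regular.

Take an irregular contact with point $z$. Let $\lambda$ maximize $H(z,\lambda\eta)\lambda^{-\epsilon_0}$, and round $H(z,\lambda\eta)$ up to a power of two $R$. Then $R\ge A$ and $\lambda\le R^{1/\epsilon_0}$. Outside an event of probability $O(\eta^\infty)$, both $R$ and $|x|$ are smaller than any fixed negative power of $\eta$. This follows from Proposition \ref{prop:est}, at small scales through the last paragraph of the proof of Lemma \ref{lem:local}.

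Put $S=R^2$ and pass to the scale $\eta'=S^{C_3}\lambda\eta$. Choose a grid point as the origin, so that $z\in[-1,1]\times[1,2]$. By maximality, $H(z,\lambda'\lambda\eta)\le R\lambda'^{\epsilon_0}$ for dyadic $\lambda'\ge1$. So the data of the slab $[0,3]$ are $S$-regular, and $m$ is attained on $[-S,S]\times\{3\}$. (Beyond macroscopic distances the upper bound in the regularity comes from (a).) Since the deficit of $z$ is small, the event
\begin{equation}\label{eq:far}
E=\bigl\{f(x)+\M(x,0;y,3)+\psi(y)\le f(0)+\psi(0)+S\ \text{ for }|x|\ge5W,\ y\in\R,\ \psi\in\{g,g'\}\bigr\}
\end{equation}
holds. The event $\mathcal R$ fails, by Lemma \ref{lem:local}(i).

Condition on $\M$ outside the slab. Lemma \ref{lem:screen} applies to $U_W$ and $E$, and gives
\begin{equation*}
\PP(E\setminus\mathcal R)\le2e^{-S^c}\PP(E\cap\mathcal R).
\end{equation*}
On $E\cap\mathcal R$, parts (ii) and (iii) give a contact of level $m$ at the scale $\eta^*=4W^2\eta'\le R^C\eta$. Approximating $\mathbf m$ by a function of the outside replaces $F_\eta$ by $F_{\eta^*}$.

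Each contact at the scale $\eta^*$ arises from at most $R^C$ choices of $I$, $\lambda$, and the origin, because almost every level is attained only once on a given section. Therefore
\begin{equation*}
N(\eta)-N_{\rm reg}(\eta)\le\sum_{R\ge A}R^Ce^{-R^c}N(R^C\eta)+O(\eta^\infty).
\end{equation*}
By \eqref{eq:record} this is at most $N(\eta)/2$ for large $A$.
\end{proof}

\subsection{The standard split}
We work at a small scale $\eta$. Fix a large $D\ge A+3$ and a tolerance $\gamma>0$. Consider a slab of length $s_2$, with the window $V_0=[-\varepsilon,\varepsilon]$ on its bottom and the windows $V_\pm=\pm D+[-\varepsilon,\varepsilon]$ on its top. Before the limit, let $\iota=1$ if all weights from $V_0$ to $V_\pm$ lie in $[-C_\gamma,C_\gamma]$ and the following hold for each type of extreme geodesics:
\begin{itemize}
\item all geodesics from $V_0$ to $V_-\cup V_+$ have a common point in the first fifth of the slab, and another in the middle fifth;
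\item after a section $s'$ close to the top, those ending in $V_-$ have a common point, those ending in $V_+$ have a common point, and the two families stay on opposite sides of $x=0$.
\end{itemize}
Otherwise let $\iota=0$. Choose $s_2$ large, then $s'$, and then $\varepsilon$ and $C_\gamma$. By Lemma \ref{lem:coal} and Proposition \ref{prop:est}, $\PP(\iota=0)\le\gamma^2$ in the limit. Let $\kappa^0$ be $\iota$ times the label of the triple formed by the centers of the windows.

Suppose that all geodesics from $p$ to $q$ pass through $V_0$ and $V_-$, and all geodesics from $p$ to $q'$ pass through $V_0$ and $V_+$. If $\iota=1$, then
\begin{equation}\label{eq:same}
\kappa=\kappa^0.
\end{equation}
Indeed, for both triples $\Pi=\Pi'$ until the middle fifth. From the first fifth until $s'$, the two triples have the same extreme geodesics. After $s'$ there are no common points: a later meeting would produce a geodesic to $q$ through $V_+$.

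Take $W>C_\gamma$ with $\PP(U_W)\ge1-\gamma^2$. Let $X$ consist of the truncated bottom-to-top values in this slab, and let $\nu=\PP((X,\kappa^0,\iota)\in\cdot\,,U_W)$. Put $k_\eta(X)=\nu(\kappa^0\mid X)$. Let $\mathcal X$ be the set of $X$ where $\nu(\iota=0\mid X)\le\gamma$, and where the $X$-marginal of $\nu$ has density at least $1-\gamma$ with respect to that of $\nu^+/\PP(U_W)$. Markov's inequality gives $\nu(\mathcal X)\ge1/2$ for small $\gamma$. By \eqref{eq:screen}, for every $E$ allowed in Lemma \ref{lem:screen} and $X\in\mathcal X$,
\begin{equation}\label{eq:standard}
\bigl|\E[\kappa^0\mid X,U_W,E]-k_\eta(X)\bigr|+\PP(\iota=0\mid X,U_W,E)\le C\gamma.
\end{equation}
The objects $\nu$, $\mathcal X$, and $k_\eta$ do not depend on the triple $(p;q,q')$.

\subsection{Gates}
Take five consecutive slabs of lengths $s_1,s_2,s_1,1,s_1$, ending at the top of a grid slab $I$. Choose an integer point as the origin of $x$. Suppose that $(I,m)$ is a regular contact whose point is within distance $1$ of $x=0$. Then, outside an event of probability $O(\eta^\infty)$, the data of the union of the five slabs are $A'$-regular, where $A'\ge2D$ depends only on $A,D,s_2$. The event $E$ of \eqref{eq:far}, for this union and with $S=A'$, holds. The level $m$ lies in an interval of length
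\begin{equation*}
\Lambda=(g'-g)(A+1)-(g'-g)(-A-1),
\end{equation*}
which is bounded. Below, constants may depend on $\gamma$. We will take $W$ large, $K=W^{1+\beta/2}$, and $s_1$ from Lemma \ref{lem:spike}. Normalize $f(0)=g(0)=g'(0)=0$.

Let $\hat f$ be the best total, including $f$, of a path to the bottom of the fourth slab which uses $V_0$ at both ends of the first slab, and one of $V_\pm$ at both ends of the third. Define $\hat g,\hat g'$ on the top of the fourth slab in the same way, using $V_\pm$ in the fifth. Writing $\M(x,y)$ for weights across the fourth slab, set
\begin{equation*}
T_\pm=\max_{x,y\in V_\pm}\bigl(\hat f(x)+\M(x,y)+\hat g(y)\bigr),\qquad Z=T_--T_+,
\end{equation*}
and define $T'_\pm$ with $\hat g'$. The \emph{gate} $\mathcal G$ is the intersection of $E$ with the following events.
\begin{enumerate}[(1)]
\item In the second slab, $U_W$ holds and $X\in\mathcal X$.
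\item The first, third, and fifth slabs contain spikes as in Lemma \ref{lem:spike}, over $V_0$, $V_\pm$, and $V_\pm$. They are adjusted to the data and to $X$ so that $|\max_{V_\pm}\hat f-2K|\le1$ and $|\max_{V_\pm}\hat g-K|\le1$.
\item In the fourth slab $U_W$ holds, and all weights from $V_\pm$ to $V_\mp$ are below $-2D$. Each of $T_\pm,T'_\pm$ exceeds the sum of the maxima of its two boundary functions minus $D$.
\item $0<Z<\Lambda$.
\end{enumerate}

\begin{lemma}\label{lem:gate}
Fix $A'$-regular data. On $\mathcal G$, all optimal paths for $T$ use $V_0$ and $V_-$, and all optimal paths for $T'$ use $V_0$ and $V_+$. Moreover,
\begin{equation}\label{eq:gate}
\PP(\mathcal G,\ X\in\cdot)\ge c_\gamma\,\Lambda\,\PP(E)\,\nu(X\in\cdot\,\cap\mathcal X).
\end{equation}
\end{lemma}
\begin{proof}
By (2) and (3), the totals $T_\pm,T'_\pm$ are at least $3K-C$. A path from $|x|\le5W$ which misses a spike has total at most $2K+CW$. Paths from $|x|\ge5W$ are controlled by $E$. Paths which change sides in the fourth slab lose, by (3). So $T=\max T_\pm$ and $T'=\max T'_\pm$. Monotonicity of the level gives $T'_--T'_+\le Z-\Lambda$. Now (4) proves the first claim.

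Let $U$ consist of the bounds by $e_W$ in (1)--(3), together with the bound $2K$ on crossings of spikes. On $U$, a path from $|x|\ge5W$ which touches $|x|=2W$ has total at most $6K+CW-cW^{1+\beta}$. So Lemma \ref{lem:screen} applies to the union of the five slabs. It therefore suffices to prove \eqref{eq:gate} with $E$ omitted. Condition on the second slab. Then (2) has probability at least $c_\gamma$, by Lemma \ref{lem:spike}. Condition on the spikes too. It remains to bound the probability of (3) and (4) from below by $c\Lambda'$, where $\Lambda'=\min(\Lambda,1)$.

Condition (3) consists of six inequalities for variables allowed in \eqref{eq:stein}. Let $\chi\in[0,1]$ be a smooth function of these variables, vanishing unless (3) holds, and equal to one if it holds with margin $1$. Let $\varphi$ increase smoothly from $0$ to $1$ inside $(0,\Lambda')$, with $\varphi'\le2/\Lambda'$. Put $G=\varphi(Z)\chi$. By \eqref{eq:stein} and stationarity,
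\begin{equation*}
\E[(Z-Z^a)(G-G^a)]\le Ca\bigl(\PP(\text{(3) and (4)})/\Lambda'+\PP(\chi<1)\bigr).
\end{equation*}
By (2), $Z$ differs from $\M(-D,-D)-\M(D,D)$ by at most $4$ plus the oscillations of $\M$ over the windows. So $Z$ is tame, with constants independent of $D$ and $\gamma$. The left side is thus at least
\begin{equation*}
\PP(Z>1,\ Z^a<0)-C\sqrt{\PP(\chi<1)}.
\end{equation*}
By locality and Proposition \ref{prop:est}(d), there are $a$ and $c>0$ such that the first probability is at least $c$ for all $D\ge a$. Finally, $\PP(\chi<1)$ is as small as we like when $D$ and $W$ are large. This fixes $D$ and completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:const}}
For $X\in\mathcal X$, the weight from $x\in V_0$ to $y\in V_-\cup V_+$ is a function of $x$ plus a function of $y$. So on $\mathcal G$ the minimal deficit vanishes on the bottom of the second slab, and is positive on its top. Hence $s_*$ lies in that slab, and only boundedly many gates of a given scale can occur together.

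Condition on $\M$ outside the second slab, and on $X$. The gate is then either empty or equal to $U_W\cap E$, and Lemma \ref{lem:screen} applies to the second slab. By \eqref{eq:same}, \eqref{eq:standard}, and Jensen's inequality, for any number $k_1$ we have, given the outside of the five slabs,
\begin{equation*}
\E[\,|k-k_1|;\mathcal G]\ge\E\bigl[(|k_\eta(X)-k_1|-C\gamma)^+;\mathcal G\bigr].
\end{equation*}
Here $C$ does not depend on $\gamma$. Apply \eqref{eq:gate}, and sum over the positions of the gate. As before, approximate $\mathbf m$ by a function of the outside. The sum of the expectations of $\Lambda\one_E$, on $F_\eta$ and on regular data, is at least $N_{\rm reg}(\eta)/\eta-o(1)$. Thus at the scales of Lemma \ref{lem:contacts},
\begin{equation}\label{eq:density}
\E[\,|k-k_1|;\mathbf m\in\mathsf A]+o(1)\ge c_\gamma\,\pi_0\int_{\mathcal X}(|k_\eta-k_1|-C\gamma)^+d\nu.
\end{equation}

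Let $k_1$ lie in the essential range of $k$ on the event that the triple splits. Given $\gamma'>0$, choose $s_0$ so that $\{|k-k_1|\le\gamma',\ s_0<s_*<1-s_0\}$ has positive probability. Approximate this event by $\{\mathbf m\in\mathsf A\}$, so that the expectation in \eqref{eq:density} is at most $2\gamma'\pi_0$. The integral is then at most $3\gamma'/c_\gamma$ for a set of dyadic scales of lower density at least $2/3$.

Do the same for a second value $k_2$, coming from any triple. The two sets of scales intersect, so $|k_1-k_2|\le2C\gamma+12\gamma'/c_\gamma$. Let $\gamma'\to0$, and then $\gamma\to0$.\qed

\section{Invariance of Brownian motion}\label{sec:brown}

Write $(\psi\diamond\M_{s,u})(y)=\max_x(\psi(x)+\M(x,s;y,u))$.

\begin{proposition}\label{prop:brown}
For each $\M\in\mathfrak C$ there is a two-sided Brownian motion $B$, with zero drift and positive variance and independent of $\M_{0,s}$, such that $B\diamond\M_{0,s}$ has the same law of increments as $B$ for every $s>0$.
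\end{proposition}
\begin{proof}
Let $p_R=(0,-R)$ and $B^R(y)=\M(p_R;y,0)-\M(p_R;0,0)$. Apply Proposition \ref{prop:est} at the scale corresponding to $R$. On the spatial range of that scale, increments of $\M(p_R;\cdot,s)$ over distance $a$ are $\sqrt a$ times tame variables, for $-R/2\le s\le0$. Beyond that range we have the upper bound (a).

Hence for $R\ge2\tau_\eta$, the geodesics from $p_R$ to a bounded part of the section $0$ cross the section $-\tau_\eta$ within $|x|\le K\eta^2$, with high probability for large $K$. Then $B^R(y)$ lies between the corresponding increments from the two sources $(\pm K\eta^2,-\tau_\eta)$. These two increments are ordered. The crossing inequality shows that $\E\M(0,0;y,1)$ is concave in $y$, hence locally Lipschitz, uniformly over $\mathfrak C$. So their expectations differ by at most $C_K|y|/\eta$.

It follows that $B^R$ converges in probability to a continuous process $B$. The limit is unchanged by a bounded shift of the sources, so $B$ has stationary increments. By locality, distant increments are asymptotically independent. The composition law shows that the law of $B$ is invariant.

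Let $F$ be a bounded smooth function of increments of $B^R$ between points $y_i$. Let $G$ be one of increments between points $y'_j$, lying to the right of all $y_i$. Apply \eqref{eq:ibp} before the limit, shifting the source and targets of $G$ by $a\in[0,a_0]$. In scaled variables,
\begin{equation*}
\frac d{da}\E[G^aF]=\sum_{i,j}\E[(\partial_jG)^a\,\partial_iF\,\kappa_{ji}]+O(\delta).
\end{equation*}
By Lemma \ref{lem:coal}, with probability tending to one as $R\to\infty$, all the extreme geodesics of each type coincide across a middle slab. On this event $\kappa_{ji}$ is a term independent of $i,j$, minus the label of the triple $(p_R;(y_i,0),(y'_j+a,0))$, and this triple splits.

By Proposition \ref{prop:const}, along any further subsequence these labels can be replaced by one constant. Since $\sum_i\partial_iF=0$, all terms independent of $i$ cancel. Integrate over $a$, and let $\delta\to0$ and then $R\to\infty$. We get $\E[G^{a_0}F]=\E[GF]$ for the process $B$. Letting $a_0\to\infty$ shows that $B$ has independent increments.

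So $B$ is a Brownian motion. Its drift vanishes because $B(y)/\sqrt{|y|}$ is tame. If its variance were zero, $\max_x\M(x,0;y,1)$ would not depend on $y$. By locality it would be deterministic, contrary to Proposition \ref{prop:est}(d).
\end{proof}

\section{Identification of the limit}\label{sec:ident}

Fix $\M\in\mathfrak C$, and rescale $x$ so that $B$ has variance $2$. Let $\mathbb Q$ be the $\sigma$-finite law of $B+z$, where $z$ has Lebesgue measure. We use the following facts about $\LL$.

It has independent increments, the composition law, and scale invariance with $\tau_\eta=\eta^3$. It satisfies Proposition \ref{prop:est}(a)--(c) \cite{DOV}. It is local, by the argument of Section \ref{sec:limits} applied to exponential last passage percolation \cite{DV}. The evolution $\psi\diamond\LL_{0,s}$ is the KPZ fixed point \cite{NQR}, which is the limit of the homogeneous TASEP and preserves $B$ \cite{MQR}. For that TASEP in equilibrium, reversing time amounts to negating the height. In the limit, under $\mathbb Q$,
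\begin{equation}\label{eq:reversal}
(B,\ B\diamond\LL_{0,s})\stackrel d=(-(B\diamond\LL_{0,s}),\ -B).
\end{equation}
Finally, we use \cite[Theorem 1.1]{DZ}: a random function of rational pairs of space-time points extends to a directed landscape if it satisfies the reverse triangle inequality, is independent over disjoint time intervals, and has, from each starting point, the space-time finite-dimensional laws of the narrow wedge KPZ fixed point.

\subsection{Switching between two times}
Let $B'=B\diamond\M_{0,s}$ with $s$ fixed. For $x\le y$ put
\begin{equation*}
Y_-(w)=B'(x)-B(x-w),\qquad Y_+(w)=B(y+w)-B'(y),
\end{equation*}
and let $\mathcal B$ denote the increments of $B'$ on $[x,y]$. In this subsection \emph{nearly} means up to $O(w^{-\infty})$, in total variation for laws. By locality, $B'(x)-B(x)$ is nearly a function of $\M$ and of the increments of $B$ within distance $w^c$ of $x$, for any $c>0$.

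For $w\le w'\le2w$, the Gaussian $Y_-(w')-Y_-(w)$ is nearly independent of $Y_-(w)$. So the $k$-th cumulant of $Y_-(w)$ is nearly $2w\one_{k=2}+c_k(s)$, for some numbers $c_k(s)$.

\begin{lemma}\label{lem:switch}
For $y-x\le w^C$, the variables $Y_-(w)$, $\mathcal B$, and $Y_+(w)$ are nearly independent. Their laws are nearly determined by the numbers $c_k(s)$.
\end{lemma}
\begin{proof}
Let $w_0=\sqrt w$ and $Y^0_\pm=Y_\pm(w_0)$. Put
\begin{equation*}
V_-=B(x-w_0)-B'(x-2w_0),\qquad V_+=B'(y+2w_0)-B(y+w_0).
\end{equation*}
By locality, $V_-$, $(Y^0_-,\mathcal B,Y^0_+)$, and $V_+$ are nearly independent. On the other hand, $V_-+Y^0_-$, $\mathcal B$, and $Y^0_++V_+$ are increments of $B'$ on disjoint intervals, hence independent. For $|\theta_\pm|\le w^{-1/3}$ we have $|\E e^{\mathbf i\theta_\pm V_\pm}|\ge1/2$. Dividing, we get in $L^1$
\begin{equation*}
\E\bigl[e^{\mathbf i\theta_-Y^0_-+\mathbf i\theta_+Y^0_+}\mid\mathcal B\bigr]=\prod_\pm\frac{\E e^{\mathbf i\theta_\pm(Y^0_\pm+V_\pm)}}{\E e^{\mathbf i\theta_\pm V_\pm}}+O(w^{-\infty}).
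\end{equation*}
The variables $Y_\pm(w)$ are obtained from $Y_\pm^0$ by adding nearly independent Gaussians of variance $2(w-w_0)$. These suppress all other $\theta_\pm$. Fourier inversion and the tail bounds give the first claim.

For $x=y$ the sum $Y_-+Y_+$ is Gaussian, so the cumulants of $Y_+$ are nearly $2w\one_{k=2}-c_k(s)$. Since $|\theta_\pm|\sqrt{w_0}\le w^{-1/12}$, Taylor expansion shows that the cumulants nearly determine the characteristic functions above. This gives the second claim.
\end{proof}

\begin{lemma}\label{lem:cubic}
We have $c_k(s)=0$ for $k\ne3$, $c_3(s)=sc_3(1)>0$, and $\tau_\eta\asymp\eta^3$.
\end{lemma}
\begin{proof}
Let $B''=B'\diamond\M_{s,s+s'}$. By Lemma \ref{lem:switch} and locality, $B'(-w)-B(-2w)$ and $B''(0)-B'(-w)$ are nearly independent. So $c_k$ is additive in $s$. Our estimates hold uniformly at all scales, which gives $|c_k(\tau_\eta)|\le C_k\eta^k$. Hence $c_k(s)=sc_k(1)$.

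Take $s=1$ and $x=y=0$, and let $N=Y_-+Y_+=B(w)-B(-w)$. By near independence, $c_3(1)$ is the limit of the joint cumulant of $(Y_-,N,N)$. Let $x_*$ be the maximizer in the definition of $B'(0)$, clipped to $[-w,w]$. Gaussian integration by parts shows that this cumulant equals $2\E[Nx_*]$.

The maximizer is nondecreasing in the increments of $B$. So $\E[Nx_*]\ge\E[N_1x_*]$, where $N_1=B(1)-B(-1)$. Condition on $\M$ and on the part of $B$ independent of $N_1$. Then $x_*$ is a nondecreasing function of $N_1$. It passes from below $-1/2$ to above $1/2$ within a tame distance of zero. Therefore $c_3(1)\ge c$.

This too holds at all scales. So $\tau_\eta c_3(1)\asymp\eta^3$ for every $\eta>0$. It follows that $|c_k(1)|\le C_k\eta^{k-3}$ for every $\eta>0$, and hence $c_k=0$ for $k\ne3$.
\end{proof}

Both lemmas apply to $\LL$ as well. Rescale $s$ in $\M$ so that the two models have the same $c_3$.

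\subsection{Replacement}
\begin{proposition}\label{prop:replace}
Under $\mathbb Q$, the pairs $(B,B\diamond\M_{0,s_1})$ and $(B,B\diamond\LL_{0,s_1})$ have the same law for every $s_1>0$.
\end{proposition}
\begin{proof}
Let $\mathsf a$ and $\mathsf b$ be finite on nonempty finite sets, with $\mathsf a=-\infty$ and $\mathsf b=+\infty$ elsewhere. Put
\begin{equation*}
\mathcal I(s)=\mathbb Q\bigl(B\ge\mathsf a,\ B\diamond\LL_{0,s}\diamond\M_{s,s_1}\le\mathsf b\bigr),
\end{equation*}
with independent $B,\LL,\M$. Average $\mathcal I$ over a horizontal shift of $\mathsf a$ and a vertical shift of $\mathsf b$, with any bounded, compactly supported density. We will show that after averaging,
\begin{equation}\label{eq:step}
|\mathcal I(s+\eta^3)-\mathcal I(s)|\le C\eta^{7/2},
\end{equation}
uniformly in $s$. Summing gives $\mathcal I(0)=\mathcal I(s_1)$ for almost all shifts, and by continuity for all of them. These numbers determine the joint laws.

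By \eqref{eq:reversal}, both terms in \eqref{eq:step} have the form $\E\,\mathbb Q(B\ge\tilde{\mathsf a},\ B'\le\tilde{\mathsf b})$. Here $B'$ is $B$ evolved for time $\eta^3$ by $\LL$ or by $\M$, and
\begin{equation*}
\tilde{\mathsf a}(x)=\max_y\bigl(\LL(x,0;y,s)+\mathsf a(y)\bigr),\qquad\tilde{\mathsf b}(x)=\min_y\bigl(\mathsf b(y)-\M(x,s+\eta^3;y,s_1)\bigr)
\end{equation*}
are independent of $(B,B')$. In law, the shifts act directly on these barriers.

Fix a small $\gamma>0$, and put $w=\eta^{2-\gamma}$ and $\hat\eta=\eta^{1-\gamma}$. At a cost $O(\eta^\infty)$, we may remove the barriers outside $|x|\le\eta^{-\gamma}$ before shifting, and restrict to $|B(0)|\le\eta^{-\gamma}$. At the same cost we may assume that in the remaining region $|B'-B|\le\hat\eta$, and that $B$ oscillates by at most $\hat\eta$ over distances $3w$. Condition on the barriers.

\emph{Case 1: $\tilde{\mathsf b}(x')-\tilde{\mathsf a}(x)>2\hat\eta$ whenever $|x-x'|\le2w$.}
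Cut the region into blocks of length $w$. Call a block \emph{low} if $B<\tilde{\mathsf a}$ somewhere on it, and \emph{high} if $B'>\tilde{\mathsf b}$ somewhere on it. A low block and a high block cannot be equal or adjacent. Let $\mathcal E_k^-$ be the event that there are $k$ blocks, from left to right, which are alternately low and high, starting with a low one. Define $\mathcal E_k^+$ starting with a high one. Considering the longest such sequence gives
\begin{equation*}
\one\{B\ge\tilde{\mathsf a},\ B'\le\tilde{\mathsf b}\}=1+\sum_{k\ge1}(-1)^k\bigl(\one_{\mathcal E_k^-}+\one_{\mathcal E_k^+}\bigr).
\end{equation*}

The event $\mathcal E_k^-$ is decided by an exploration. Follow $B$ to the end of the first low block, skip one block, follow $B'$ to the end of the next high block, skip one block, and so on. The same works for $\mathcal E_k^+$.

By locality, each $B'$-stage together with its two skipped blocks is independent of the rest of the exploration, given its starting position and height, up to $O(\eta^\infty)$. For each possible last block, it is a function of $(Y_-,\mathcal B,Y_+)$. By Lemmas \ref{lem:switch} and \ref{lem:cubic} at scale $\eta$, its law is the same for both models up to $O(\eta^\infty)$. There are polynomially many stages and possible endpoints. So this case contributes $O(\eta^\infty)$ to \eqref{eq:step}.

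\emph{Case 2: otherwise.}
We bound each term separately. Let $\mathsf a^*(x)$ be the maximum of $\tilde{\mathsf a}$, and $\mathsf b^*(x)$ the minimum of $\tilde{\mathsf b}$, over $[x-3w,x+3w]$. Our event implies $\mathsf a^*-\hat\eta\le B\le\mathsf b^*+2\hat\eta$. There is an interval of length $w$ on which $\mathsf b^*-\mathsf a^*\le2\hat\eta$. At each of its points $y$, both $B-\mathsf a^*$ and $\mathsf b^*-B$ are within $5\hat\eta$ of zero, and within $5\hat\eta$ of their minima.

Fix $y$. Integrating the two conditions of being near zero over $B(0)$ and over the vertical shift gives $C\hat\eta^2$. Of the two remaining events, one is increasing and the other is decreasing in $B-B(y)$, so they are negatively correlated. Now integrate over $y$ and over the horizontal shift. By Lemma \ref{lem:nearmax}, the total is at most
\begin{equation*}
C\,\frac{\hat\eta^2}{w}\,\bigl(\eta^{2-C\gamma}\bigr)^2\le\eta^{4-C\gamma}.
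\end{equation*}
This proves \eqref{eq:step}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:DL}}
By Proposition \ref{prop:replace}, $\psi\diamond\M_{0,s}$ and $\psi\diamond\LL_{0,s}$ have the same law for $\mathbb Q$-almost every $\psi$. With positive measure, a Brownian path approximates a given bounded continuous function on a long interval, and grows at most linearly outside it. Both evolutions are contractions in the uniform norm and obey the bound (a). So the laws agree for all bounded continuous $\psi$. By decreasing limits they agree for all upper semicontinuous $\psi$ bounded above.

The Markov property now identifies the space-time law of $\M(p,\cdot)$ with the narrow wedge KPZ fixed point. By \cite[Theorem 1.1]{DZ}, the rescaled $\M$ is a directed landscape.

Thus every element of $\mathfrak C$ has the law of $a_1\LL(x/a_2,s;y/a_2,u)$ for some $a_1,a_2>0$. Since $\mathfrak C$ is compact, these parameters lie in a compact subset of $(0,\infty)^2$. Given $L$, choose $\delta$ with $\tau(\delta)=L$. Choose $(a_1,a_2)$ measurably so as to minimize the distance to the law of $\M_\delta$, and put $\sigma(L)=a_1/\delta$ and $\ell(L)=a_2/\delta^2$. This gives the convergence.

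Finally, compare the limits along $L$ and $\lambda L$. Scale invariance of $\LL$ and convergence of types give $\sigma(\lambda L)/\sigma(L)\to\lambda^{1/3}$ and $\ell(\lambda L)/\ell(L)\to\lambda^{2/3}$.\qed

\appendix
\section{Near maxima of a Brownian motion plus a function}

\begin{lemma}\label{lem:nearmax}
Let $\psi\not\equiv-\infty$ be upper semicontinuous and bounded above on an interval of length $L\ge1$. For $\varepsilon,\gamma\in(0,1)$, the expected length of the set where $B+\psi$ is within $\varepsilon$ of its maximum is at most $C_\gamma\varepsilon^2(L/\varepsilon^2)^\gamma$.
\end{lemma}
\begin{proof}
Cut the interval into $m\asymp L/\varepsilon^2$ blocks of length about $\varepsilon^2$. Let $p_i$ be the probability that block $i$ meets the set. Let $p_i'$ be the probability that all maximizers lie in block $i$ or its two neighbors, so that $\sum p'_i\le3$.

Add to $B$ the function which equals $2\varepsilon$ on block $i$ and decays linearly to zero on its neighbors. This maps the first event into the second. The added function has bounded Cameron--Martin norm, so H\"older's inequality gives $p_i\le C_\gamma(p'_i)^{1-\gamma}$. Hence $\sum p_i\le C_\gamma m^\gamma$.
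\end{proof}

\end{document}
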